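\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\lp}{\preccurlyeq}
\newcommand{\LL}{\langle L\rangle^{C}}
\newcommand{\pv}{\operatorname{p.v.}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}

\title[Inviscid damping for pipe flows]{Linear inviscid damping and vorticity depletion for three dimensional pipe flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove linear inviscid damping, with optimal rates, for the three dimensional Euler equations near the Hagen--Poiseuille flow in a circular pipe. For non-axisymmetric perturbations we treat all monotone profiles with a non-degenerate axis that satisfy Rayleigh's criterion. We determine the exact order of vorticity depletion at the axis, and show that the transverse velocity on the centerline decays like $t^{-(1+\sqrt5)/2}$.
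\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The flow through a circular pipe has been a test case for the theory of hydrodynamic stability since the experiments of Reynolds \cite{Rey}. Rayleigh \cite{Ray} showed in 1892 that, without viscosity, the parabolic Hagen--Poiseuille profile has no exponentially growing modes, axisymmetric or not; see also \cite{BaGi,DMS}. This does not determine the fate of a perturbation. The inviscid problem has continuous spectrum, and in three dimensions the kinetic energy can grow algebraically \cite{EP,Lan}. For the viscous problem, linear stability at large Reynolds numbers was proved by Chen--Wei--Zhang \cite{CWZ}. Here we study the inviscid initial value problem.

In two dimensions the corresponding theory is well developed. Mixing of the vorticity makes the velocity decay, an effect known as inviscid damping; see \cite{Zil,WZZ1,Jia,GNRS} for monotonic shear flows. At a critical point of the profile mixing is weak, and the usual rates survive only because the vorticity is depleted there. Depletion was observed by Bassom--Gilbert \cite{BG} and Bouchet--Morita \cite{BM}. It was proved by Wei--Zhang--Zhao \cite{WZZ2} for shear flows and by Bedrossian--Coti Zelati--Vicol \cite{BCV} for vortices, see also \cite{IJ}. Ionescu--Iyer--Jia \cite{IIJ} obtained quantitative depletion for shear flows without symmetry. The optimal rates on the torus were reached in \cite{CJWZ,BCJ}, and Dahne--Jia \cite{DJ} have recently treated a planar dipole.

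For plane parallel flows in three dimensions, Squire's transformation reduces the equation for the normal velocity to the planar one. There is no such reduction in a pipe. Moreover, every smooth axisymmetric profile has a critical point on the axis, exactly where the coefficients of the Rayleigh equation are singular. As far as we know, it has remained open whether general perturbations of the Hagen--Poiseuille flow are damped at a definite rate, and even whether their energy stays bounded in a periodic pipe when the streamwise average is removed.

In this paper we answer both questions, with optimal rates. We also find the order of depletion at the axis, and show that in an infinite pipe Landahl's lower bound \cite{Lan} on the growth of the energy is sharp.

\subsection{Main equations}
Let $\D$ be the unit disc, and let $(r,\theta,z)$ be cylindrical coordinates on the pipe $\D\times\T$ or $\D\times\R$. We write $x\in\D$ for the transverse variable and $u_\perp$ for the transverse part of a vector $u$. The Euler equations linearized at the flow $U(r)e_z$ are
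\begin{equation}\label{euler}
\partial_tu+U\partial_zu+U'u^re_z+\nabla p=0,\qquad \operatorname{div}u=0,\qquad u^r|_{r=1}=0.
\end{equation}
Smooth data, always assumed divergence free and tangent to the wall, give global smooth solutions. The $z$-independent part is explicit: $u_\perp$ is stationary and $u^z=u_0^z-tU'u_0^r$. This is the lift-up effect of \cite{EP}.

Consider a mode with cylindrical components $e^{i(kz+n\theta)}(v^r,v^\theta,v^z)(t,r)$, $k\ne0$, and put
\[
\phi:=rv^r,\qquad K:=n^2+k^2r^2,\qquad Q:=rU'/K.
\]
Then $\phi|_{r=1}=0$ and, as we recall in section \ref{sec:rep},
\begin{equation}\label{ray}
(\partial_t+ikU)\Big[\frac{\phi}{r}-\partial_r\Big(\frac{r\partial_r\phi}{K}\Big)\Big]+ikQ'\phi=0.
\end{equation}
For $n\neq0$ the role of the vorticity is played by
\begin{equation}\label{omega}
\omega:=\frac{n^2}{2U'}\Big[\frac{\phi}{r}-\partial_r\Big(\frac{r\partial_r\phi}{K}\Big)\Big].
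\end{equation}
When $k=0$ this is the axial vorticity, up to a smooth nonvanishing factor. For smooth data $\omega$ is in general of size $r^{|n|}$ near the axis.

\subsection{The main results}
We move with the fluid on the axis, and we reverse $z$ and rescale time if necessary. The Hagen--Poiseuille flow $1-r^2$ then becomes $U=r^2$.

\begin{assumption}\label{ass}
The profile is $U(r)=b(r^2)$, where $b\in C^\infty([0,1])$ satisfies
\[
b(0)=0,\qquad b(1)=1,\qquad b'>0,\qquad b''\ge0.
\]
\end{assumption}

Given $b'>0$, the condition $b''\ge0$ is equivalent to Rayleigh's criterion that $Q'$ does not change sign, for all $k$ and all $n\ne0$; see \eqref{gamma}. No spectral hypothesis is made. We write $u=u_{\rm ax}+u_{\rm na}$ for the decomposition into the modes with $n=0$ and with $n\ne0$.

\begin{theorem}\label{thm1}
There is an absolute constant $m$ with the following property. Let $U$ satisfy Assumption \ref{ass}, and let $u$ solve \eqref{euler} in $\D\times\T$ with smooth data such that $\int_\T u_0\,dz=0$. Then the following hold for $t\ge0$.

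(i) Inviscid damping:
\begin{equation}\label{damp}
\|u^r_{\rm na}(t)\|_{L^2}+\|\nabla p_{\rm na}(t)\|_{L^2}\lesssim\langle t\rangle^{-2}\|u_0\|_{H^m}.
\end{equation}
For the Hagen--Poiseuille flow, in addition,
\begin{equation}\label{dampax}
\|u^r_{\rm ax}(t)\|_{L^2}+\|\nabla p_{\rm ax}(t)\|_{L^2}\lesssim\langle t\rangle^{-2}\sqrt{\log(2+t)}\,\|u_0\|_{H^m}.
\end{equation}

(ii) Bounded energy and scattering: suppose that $U=r^2$ or that $u_{0,\rm ax}=0$. Then $\|u(t)\|_{L^2}\lesssim\|u_0\|_{H^m}$, and there is $u_\infty\in L^2$ with $u^r_\infty=0$ such that
\begin{equation}\label{scat}
\|u(t,x,z+tU)-u_\infty(x,z)\|_{L^2}\lesssim\langle t\rangle^{-1}\sqrt{\log(2+t)}\,\|u_0\|_{H^m}.
\end{equation}
The logarithm can be omitted if $u_{0,\rm ax}=0$.

(iii) Asymptotics on the centerline: let $\sigma:=(1+\sqrt5)/2$. There is a continuous vector function $\mathbf A(z)$, linear in $u_0$, such that for $t\ge1$,
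\begin{equation}\label{center}
\sup_{z\in\T}\big|u_\perp(t,0,z)-t^{-\sigma}\mathbf A(z)\big|\lesssim t^{-\sigma-1/10}\|u_0\|_{H^m}.
\end{equation}
\end{theorem}

The next theorem describes the depletion and shows that the rates in \eqref{damp}, \eqref{dampax} and \eqref{center} cannot be improved.

\begin{theorem}\label{thm2}
Let $U$ satisfy Assumption \ref{ass}, and consider a smooth solution consisting of one mode $(k,n)$ with $k>0$.

(i) Vorticity depletion: if $n\neq0$, then $e^{ikUt}\omega(t)$ converges in $L^2(\D)$, as $t\to\infty$, to a function $\omega_\infty$ with
\begin{equation}\label{depl}
\omega_\infty(r)=A_{k,n}\,r^{\sqrt{n^2+4}}+O\big(r^{\sqrt{n^2+4}+1/5}\big)\qquad\text{as }r\to0.
\end{equation}
For every such $(k,n)$ the linear functional $u_0\mapsto A_{k,n}$ is nonzero. The linear map $u_0\mapsto\mathbf A$ in \eqref{center} is also nonzero.

(ii) Lower bounds: if $n\ne0$ and $v_0^r\not\equiv0$, then $\liminf_{t\to\infty}t^2\|v^r(t)\|_{L^2(\D)}>0$. If $n=0$, $U=r^2$, and $r^{-1}(\operatorname{curl}u_0)^\theta$ is nonzero on the axis, then
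\[
\liminf_{t\to\infty}\,t^2(\log t)^{-1/2}\|v^r(t)\|_{L^2(\D)}>0 .
\]
\end{theorem}

Our estimates are uniform for long waves, so they apply to the infinite pipe as well.

\begin{theorem}\label{thm3}
Let $U$ satisfy Assumption \ref{ass}, and let $u$ solve \eqref{euler} in $\D\times\R$ with smooth data that decay rapidly in $z$, together with their derivatives. Suppose that $U=r^2$ or that $u_{0,\rm ax}=0$. Then
\[
\|u(t)\|_{L^2}\lesssim\langle t\rangle^{1/2}\|\langle z\rangle u_0\|_{H^m},\qquad \|u^r(t)\|_{L^2}\lesssim\langle t\rangle^{-1/2}\|\langle z\rangle u_0\|_{H^m}.
\]
If $\int_\R u_0^r\,dz\not\equiv0$, then $\liminf_{t\to\infty}t^{-1}\|u(t)\|^2_{L^2}>0$.
\end{theorem}

\subsection{Remarks and main ideas of proof}
\emph{First}, the full velocity need not decay, since data with $u_0^r=0$ are simply transported. \emph{Second}, we have not tried to optimize $m$. \emph{Third}, the results are linear, and we treat axisymmetric modes only for the Hagen--Poiseuille flow. For these modes Assumption \ref{ass} gives only $Q'\geq0$, and zeros of $Q'$ would require a separate spectral analysis. \emph{Fourth}, a scaling count suggests that without depletion the modes $n=\pm1$ would decay only like $t^{-3/2}$ in $L^2$ and like $t^{-1}$ on the axis. The proof of \eqref{damp} uses that the depletion exponent of these modes, $\sqrt5$, is larger than $2$.

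We now describe the proof. In the variable $y=U(r)$, the Rayleigh operator with spectral parameter $c$ is, near the axis, approximately
\begin{equation}\label{model}
-\partial_y\,y\,\partial_y+\frac{n^2}{4y}+\frac{1}{y-c}.
\end{equation}
For $y\gg c$ the last term scales like the first two and is positive. The central idea, which we take from Ionescu--Iyer--Jia \cite{IIJ} (see also \cite{IJ}), is to keep such a term in the principal part. The Green's operator of the modified problem then obeys better weighted bounds than that of the Laplacian. In \eqref{model} the indicial roots move from $\pm|n|/2$ to $\pm\sqrt{n^2+4}/2$. We claim no novelty for these roots, which a Frobenius expansion gives at once. The weighted bound, Lemma \ref{lem:right}, is an estimate of Agmon type \cite{Agm}, like the entanglement inequalities in \cite{IIJ}.

In \cite{IIJ} the potential is cut off near the critical layer, and the rest is inverted by a compactness argument. We instead keep the whole potential and impose a Dirichlet condition at $y=c$. Both one-sided problems are coercive, and they are coupled through a single complex number whose imaginary part is bounded below by Rayleigh's criterion. This makes the limiting absorption principle quantitative, with constants that grow polynomially in $(k,n)$ and stay bounded as $k\to0$. The result is an expansion in singular eigenfunctions of the kind used by Case \cite{Case} and in \cite{WZZ1}. The self-adjoint formulation behind it is classical, see for example \cite{GNRS}. Coercivity estimates for the same Rayleigh operator appear in \cite{CWZ}.

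To differentiate in $c$ we rescale the two sides of the critical layer to fixed intervals, which treats the axis and the wall together. Finally, we reach the exact exponents by comparing with a hypergeometric solution of \eqref{model}. An explicit inner solution serves a similar purpose in \cite{BCJ}.

\subsection{Notations}
Constants in $\lesssim$ depend only on $b$. We write $X\lp Y$ if $X\lesssim(1+|k|+|n|)^{C}Y$ with an absolute constant $C$. The exponent in $\LL$ is also absolute and may change from line to line. We set
\[
\nu:=|n|/2,\qquad\mu:=\sqrt{\nu^2+1},\qquad \alpha_1:=\sqrt5/2-1/10>1 .
\]
In section \ref{sec:axis}, where $n$ is fixed, all constants and exponents may also depend on $n$. By complex conjugation it suffices to consider $k>0$, and we put $\tau:=kt$. Until subsection \ref{sec:ax} we assume that $n\neq0$.

\section{Spectral property and representation formula}\label{sec:rep}

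\subsection{The Rayleigh equation}
With $\mathcal D:=\partial_t+ikU$, one mode of \eqref{euler} satisfies
\[
\mathcal Dv^r+\partial_rp=0,\qquad \mathcal Dv^\theta+\frac{in}{r}p=0,\qquad \mathcal Dv^z+U'v^r+ikp=0,
\]
and $\partial_r\phi+inv^\theta+ikrv^z=0$. The last three equations give $p=\frac rK(ikU'\phi-\mathcal D\partial_r\phi)$. Substituting in the first, we obtain \eqref{ray}. This computation is valid for $n=0$ too.

Let $y:=U(r)\in(0,1)$ and $\varrho:=r^2$. The function $a(y):=\varrho b'(\varrho)/b(\varrho)$ is smooth and positive on $[0,1]$, with $a(0)=1$. Define
\[
\beta:=\frac{n^2a}{K},\qquad B:=y\beta=\frac{n^2Q}{2},\qquad\gamma:=\partial_yB,\qquad q:=\frac{\nu^2}{a},\qquad H:=-\partial_yB\partial_y+\frac qy .
\]
Then \eqref{ray}--\eqref{omega} become
\begin{equation}\label{main}
\partial_\tau\omega+iy\omega+i\gamma\phi=0,\qquad\omega=H\phi,\qquad\phi|_{y=1}=0,
\end{equation}
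and $\|v^r\|_{L^2(\D)}\approx\|\phi\|_{L^2(dy/y)}$. A direct calculation gives
\begin{equation}\label{gamma}
\gamma=\frac{n^2\big[n^2(b'+\varrho b'')+k^2\varrho^2b''\big]}{b'K^2}\ge\frac{n^4}{K^2}.
\end{equation}
Consequently, with norms taken on $[0,1]$,
\begin{equation}\label{coef}
\beta(0)=\gamma(0)=1,\quad q(0)=\nu^2,\qquad\|(\beta,\gamma,q)\|_{C^6}+\|(1/\beta,1/\gamma,1/q)\|_{L^\infty}\lp1 .
\end{equation}

Put $g:=\omega/\gamma$, $g_0:=g|_{\tau=0}$ and $G:=yHg_0$. The function $\phi e^{in\theta}$ is the scalar product of $x$ with the transverse velocity, so it is smooth on $\overline\D$. On functions of this form $H$ acts as
\[
\frac{n^2}{4b'K}\Big(k^2-\Delta+\frac{2k^2}{K}\,r\partial_r\Big),
\]
which has smooth coefficients on $\overline\D$. So $g_0e^{in\theta}$ and $(Hg_0)e^{in\theta}$ are smooth, and hence vanish to order $|n|$ at the origin. Since $y\partial_y=(2a)^{-1}r\partial_r$, we obtain
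\begin{equation}\label{data}
|g_0(1)|\lp\NN,\qquad|(y\partial_y)^jG|\lp\NN y^{3/2}\quad(j\le4),\qquad \NN:=\|\phi_0e^{in\theta}\|_{C^9(\overline\D)}.
\end{equation}
When $n$ is fixed we use the $C^{8+|n|}$ norm for $\NN$, and then $y^{3/2}$ can be replaced by $y^{1+\nu}$. For $|n|=1$ the two conventions agree.

\subsection{The self-adjoint formulation}
Let $E$ be the completion of $C_c^\infty(0,1)$ in the norm $(\int y|\partial_y\phi|^2+y^{-1}|\phi|^2\,dy)^{1/2}$. In the variable $\xi:=\log y$ this is $H^1_0(-\infty,0)$. The operator $H:E\to E^*$ is invertible, and smooth solutions have $\phi(\tau)\in E$. Equation \eqref{main} reads
\[
\partial_\tau g+iMg=0,\qquad Mg:=yg+H^{-1}(\gamma g).
\]
The operator $M$ is bounded and self-adjoint on $\mathcal H:=L^2(\gamma\,dy)$. In particular $\|g(\tau)\|_{\mathcal H}$ is conserved.

If $0<c\le1$ and $\phi\in E$ vanishes at $c$, then
\begin{equation}\label{hardy}
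\int_0^cB|\partial_y\phi|^2+\frac{\gamma|\phi|^2}{y-c}\,dy=\int_0^cB\Big|\partial_y\phi-\frac{\phi}{y-c}\Big|^2dy\ge0 .
\end{equation}
For $\phi\in C_c^\infty(0,c)$ this classical identity follows by expanding the square and integrating by parts. The general case follows by density and Hardy's inequality.

For $\zeta\notin\R$ let $\phi_\zeta:=H^{-1}\big(\gamma(M-\zeta)^{-1}g_0\big)\in E$. This function solves
\begin{equation}\label{res}
P_\zeta\phi_\zeta=\frac{\gamma g_0}{y-\zeta},\qquad P_\zeta:=H+\frac{\gamma}{y-\zeta}.
\end{equation}

\begin{proposition}\label{prop:stone}
The spectrum of $M$ lies in $[0,1]$, and $0,1$ are not eigenvalues. If $\chi_j\in C_c(0,1)$ are nonnegative and increase to $1$ on $(0,1)$, then, with limits in $E$,
\begin{equation}\label{stone}
\phi(\tau)=\lim_{j\to\infty}\lim_{\epsilon\to0+}\frac1{2\pi i}\int_0^1\chi_j(c)e^{-i\tau c}\big[\phi_{c+i\epsilon}-\phi_{c-i\epsilon}\big]\,dc .
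\end{equation}
\end{proposition}

\begin{proof}
Let $0\neq f\in\mathcal H$ and $\psi:=H^{-1}(\gamma f)$. Put $X:=\int\gamma f\overline\psi\,dy=\langle H\psi,\psi\rangle>0$ and $Y:=\int\gamma(1-y)|f|^2dy$. By \eqref{hardy} with $c=1$ and the positivity of $q$, we have $\int\gamma|\psi|^2(1-y)^{-1}dy<X$. The Cauchy--Schwarz inequality gives $X<\sqrt{XY}$, so $X<Y$. Therefore $0<\langle Mf,f\rangle_{\mathcal H}<\|f\|^2_{\mathcal H}$, which proves the first claim. It follows that $\chi_j(M)\to I$ strongly, and \eqref{stone} is Stone's formula.
\end{proof}

\section{Bounds on the modified Green's operators}

\subsection{The two sides of the critical layer}
For $c\in(0,1)$ we use the variables
\[
L:=\log(1/c),\qquad s:=\log(y/c)=\xi+L .
\]
After multiplication by $y$, the operator $H+\gamma/(y-c)$ becomes
\begin{equation}\label{P}
\PP:=-\partial_s\beta\partial_s+q+\gamma w,\qquad w:=\frac y{y-c}=\frac1{1-e^{-s}},
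\end{equation}
with $\beta,q,\gamma$ evaluated at $y=ce^s$. Note that $\gamma=\beta+\partial_s\beta$ and $|w|\le1+1/|s|$. We write $w=\widehat w(s)/s$, where $\widehat w$ is smooth, $\widehat w(0)=1$, and each derivative of $\widehat w$ is $O(\langle s\rangle)$.

We consider $\PP$ separately on $J_-:=\{s<0\}$ and on $J_+:=\{0<s<L\}$. By Hardy's inequality it maps $H^1(J_\pm)$ to $H^{-1}(J_\pm)$. On $J_-$ the operator makes sense for all $c\in[0,1]$, and its derivatives in $c$ of order at most $4$ have norm $\lp1$.

\begin{lemma}\label{lem:left}
For $c\in[0,1]$ the operator $\PP:H^1_0(J_-)\to H^{-1}(J_-)$ is coercive, and $\|\PP^{-1}\|\lp1$.
\end{lemma}

\begin{proof}
By continuity we may assume that $c>0$. From \eqref{hardy} we have $\|v\|_{L^2}^2\lp\langle\PP v,v\rangle$. By Hardy's inequality,
\[
\|\partial_sv\|^2_{L^2}\lp\langle\PP v,v\rangle+\int|w||v|^2\,ds\lp\langle\PP v,v\rangle+\|v\|_{H^1}\|v\|_{L^2}.
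\]
Hence $\|v\|^2_{H^1}\lp\langle\PP v,v\rangle$, and the Lax--Milgram theorem applies.
\end{proof}

On $J_+$ we have $w\ge1$. This is the source of depletion, since it allows weights up to $y^\mu$ in place of $y^\nu$. In the next lemma we use the variable $\xi$ and include the case $c=0$, in which $J_+=\{\xi<0\}$ and $w=1$. We denote this limiting operator by $\PP_0$.

\begin{lemma}\label{lem:right}
Let $c\in[0,1)$ and $0\le\alpha\le\mu-1/10$. If $y^\alpha f\in H^{-1}(J_+)$, then $\PP v=f$ has a unique solution with $y^\alpha v\in H^1_0(J_+)$, and
\[
\|y^\alpha v\|_{H^1(J_+)}\lp\|y^\alpha f\|_{H^{-1}(J_+)} .
\]
The constants and exponents depend on $\alpha$ but not on $c$.
\end{lemma}

\begin{proof}
By \eqref{coef} there is $y_0\in(0,1]$ with $1/y_0\lp1$ such that
\[
|q-\nu^2|+|\gamma-1|+\alpha^2|\beta-1|\le1/20\qquad\text{for }y\le y_0.
\]
Let $W:=\min\{y,y_0\}^\alpha$. For $V\in H^1_0(J_+)$,
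\[
\operatorname{Re}\langle W\PP W^{-1}V,V\rangle=\int\beta|\partial_\xi V|^2+\big(q+\gamma w-\alpha^2\beta\mathbf 1_{y<y_0}\big)|V|^2\,d\xi .
\]
For $y<y_0$ the bracket is at least $\nu^2+1-\alpha^2-1/20\ge1/20$, because $w\ge1$. For $y\geq y_0$ it is at least $q$. So $W\PP W^{-1}$ has an inverse of norm $\lp1$. Finally, $y_0^\alpha\le Wy^{-\alpha}\le1$ and $|\partial_\xi\log(Wy^{-\alpha})|\le\alpha$, so we may replace $W$ by $y^\alpha$.
\end{proof}

\subsection{The singular eigenfunctions}
For $c\in(0,1)$ let $h(\cdot,c)\in E$ be the unique function such that
\begin{equation}\label{h}
\PP h=0\ \text{ on }J_-\text{ and on }J_+,\qquad h(c,c)=1 .
\end{equation}
It exists by the two lemmas above, and it is real. We write $h=h_-(s,c)$ on $J_-$. On $J_+$ we write $h=h_+(\eta,L)$, where $\eta:=s/L\in(0,1)$.

In the rest of the paper, either $\alpha=\alpha_1$ and the estimates are uniform in $n$, or $n$ is fixed and $\alpha=\mu-1/10$.

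\begin{lemma}\label{lem:h}
(i) The map $c\mapsto h_-(\cdot,c)$ is smooth from $[0,1]$ to $H^1(J_-)$, and $\|\partial_c^jh_-\|_{H^1}\lp1$ for $j\le4$.

(ii) The map $L\mapsto h_+(\cdot,L)$ is smooth from $[0,\infty)$ to $H^1(0,1)$, with $h_+(\eta,0)=1-\eta$. For $j\le4$,
\begin{equation}\label{hplus}
\|e^{\alpha L\eta}\partial_L^jh_+\|_{H^1(0,1)}+\|\eta e^{\alpha L\eta}\partial_\eta^2\partial_L^jh_+\|_{L^2(0,1)}\lp\LL .
\end{equation}
In particular,
\begin{equation}\label{hpoint}
|\partial_L^jh_+(\eta,L)|\lp\LL e^{-\alpha L\eta},\qquad|\partial_\eta\partial_L^jh_+(1,L)|\lp\LL c^\alpha .
\end{equation}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{lem:left} and the formula $h_-=e^s-\PP^{-1}(\PP e^s)$.

For (ii), we note that $h_+$ solves $\widetilde\PP h_+=0$ with boundary values $1$ and $0$, where
\[
\widetilde\PP:=L^2\PP=-\partial_\eta\beta\partial_\eta+L^2q+\frac{L\gamma\,\widehat w(L\eta)}{\eta}
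\]
and the coefficients are evaluated at $y=e^{-L(1-\eta)}$. This operator depends smoothly on $L\ge0$, and it equals $-\beta(1)\partial_\eta^2$ at $L=0$. By \eqref{coef} and Hardy's inequality,
\begin{equation}\label{fwd}
\|e^{\alpha L\eta}(\partial_L^j\widetilde\PP)v\|_{H^{-1}}\lp\LL\|e^{\alpha L\eta}v\|_{H^1},\qquad v\in H^1(0,1),\ j\le4 .
\end{equation}
We also have
\begin{equation}\label{bwd}
\|e^{\alpha L\eta}v\|_{H^1}\lp\LL\|e^{\alpha L\eta}\widetilde\PP v\|_{H^{-1}},\qquad v\in H^1_0(0,1).
\end{equation}
For $L\ge1$ this is Lemma \ref{lem:right} rescaled, as $e^{\alpha L\eta}=c^{-\alpha}y^\alpha$. For $L\le1$ it follows from Poincar\'e's inequality, since the potential is nonnegative.

The formula $h_+=1-\eta-\widetilde\PP^{-1}(\widetilde\PP(1-\eta))$ gives the smoothness. Applying \eqref{bwd} to $h_+-(1-\eta)e^{-\alpha L\eta}$, we bound the first term in \eqref{hplus} for $j=0$. For $j\ge1$ we have $\partial_L^jh_+\in H^1_0$ and
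\[
\widetilde\PP\,\partial_L^jh_+=-\sum_{i=1}^j\binom ji(\partial_L^i\widetilde\PP)\,\partial_L^{j-i}h_+ ,
\]
so the same bound follows by induction from \eqref{fwd}--\eqref{bwd}. Multiplying these equations by $\eta$ and solving for the second derivative, we bound the second term in \eqref{hplus}, again by induction. The bounds \eqref{hpoint} follow from the Sobolev embedding on $(0,1)$ and on $(1/2,1)$.
\end{proof}

\section{The limiting absorption principle}

For $c\in(0,1)$ consider the bounded symmetric bilinear form on $E$,
\[
\mathfrak p_c(\phi,\psi):=\int_0^1B\,\partial_y\phi\,\partial_y\psi+\frac qy\phi\psi\,dy+\pv\int_0^1\frac{\gamma\phi\psi}{y-c}\,dy .
\]
By \eqref{h}, $\mathfrak p_c(h,\psi)=0$ whenever $\psi(c)=0$. Hence there is a real number $D=D(c)$ such that
\begin{equation}\label{D}
\mathfrak p_c(h,\psi)=D(c)\psi(c)\qquad\text{for all }\psi\in E .
\end{equation}

\begin{lemma}\label{lem:lap}
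As maps from $E$ to $E^*$, the operators $P_\zeta$ extend norm continuously to each of the sets $\{0<\operatorname{Re}\zeta<1,\ \pm\operatorname{Im}\zeta\ge0\}$. The boundary values $P_c^\pm$ are invertible, and
\begin{equation}\label{Ph}
P_c^\pm h=\big(D(c)\pm i\pi\gamma(c)\big)\delta_c .
\end{equation}
Consequently $\phi_{c\pm i\epsilon}$ converges in $E$ to a limit $\phi_c^\pm$ as $\epsilon\to0+$, locally uniformly in $c\in(0,1)$.
\end{lemma}

\begin{proof}
For $\phi,\psi\in E$, the function $\gamma\phi\psi$ is bounded in $L^1(0,1)$, and in $C^{1/2}$ on each compact subinterval, by a constant times $\|\phi\|_E\|\psi\|_E$. By the Plemelj--Privalov theorem its Cauchy integral is locally H\"older continuous up to the real axis, with the same bound. This proves the continuity, and shows that $P_c^\pm$ is given by the form
\[
\mathfrak p_c(\phi,\psi)\pm i\pi\gamma(c)\phi(c)\psi(c).
\]
Together with \eqref{D} this gives \eqref{Ph}.

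The form is block diagonal with respect to the decomposition
\[
E=H^1_0(J_-)\oplus H^1_0(J_+)\oplus\mathbb Ch.
\]
The first two blocks are invertible by Lemmas \ref{lem:left} and \ref{lem:right}. The third is $D\pm i\pi\gamma(c)$, which is nonzero by \eqref{gamma}. So $P_c^\pm$ is invertible. The right side of \eqref{res} extends continuously in $E^*$, by the same argument as for $P_\zeta$. The last claim follows.
\end{proof}

We can now evaluate the limit in \eqref{stone}. Define
\begin{equation}\label{IF}
I(c):=\int_0^1h(y,c)G(y)\,\frac{dy}{y}-\beta(1)g_0(1)\,\partial_yh(1,c),\qquad F(c):=\frac{\gamma(c)I(c)}{D(c)^2+\pi^2\gamma(c)^2}.
\end{equation}

\begin{proposition}\label{prop:rep}
For $c\in(0,1)$ we have
\begin{equation}\label{trace}
g_0(c)-\phi_c^\pm(c)=\frac{I(c)}{D(c)\pm i\pi\gamma(c)},\qquad\phi_c^+-\phi_c^-=2\pi i\,F(c)\,h(\cdot,c).
\end{equation}
\end{proposition}

\begin{proof}
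We pair the limit of \eqref{res} with $h$ and use \eqref{Ph}. This gives
\[
(D\pm i\pi\gamma(c))\phi_c^\pm(c)=\pv\int_0^1\frac{\gamma g_0h}{y-c}\,dy\pm i\pi\gamma(c)g_0(c).
\]
The function $g_0$ has finite energy but need not vanish at $y=1$. Testing the equation for $h$ against it therefore produces a boundary term:
\[
\int_0^1hHg_0\,dy+\pv\int_0^1\frac{\gamma g_0h}{y-c}\,dy=Dg_0(c)+\beta(1)g_0(1)\partial_yh(1,c).
\]
These two identities imply the first formula in \eqref{trace}. Subtracting the equations for $\phi_c^\pm$, we find
\[
P_c^+(\phi_c^+-\phi_c^-)=2\pi i\gamma(c)\big(g_0(c)-\phi_c^-(c)\big)\delta_c .
\]
The second formula now follows from \eqref{Ph}.
\end{proof}

By Lemma \ref{lem:h} we have $\|h(\cdot,c)\|_E\lp L^{-1/2}\LL$. Lemma \ref{lem:F} below then shows that $|F(c)|\|h(\cdot,c)\|_E$ is integrable on $(0,1)$. So \eqref{stone} and \eqref{trace} give the absolutely convergent representation
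\begin{equation}\label{rep}
\phi(\tau,y)=\int_0^1e^{-i\tau c}F(c)\,h(y,c)\,dc .
\end{equation}

\section{Bounds on the spectral density function: regularity}

We regard $D$, $I$ and $F$ as functions of $L\in(0,\infty)$. The axis corresponds to $L\to\infty$ and the wall to $L\to0$.

\begin{lemma}\label{lem:F}
For $L\ge1$ and $j\le4$,
\begin{equation}\label{DI}
|\partial_L^jD|\lp\LL,\qquad|\partial_L^jI|\lp\LL c^\alpha\NN .
\end{equation}
For all $L>0$,
\begin{equation}\label{Fb}
L^{-1}|F|+|DF|+|\partial_LF|+L^{1/2}|\partial_L^2F|\lp\LL c^\alpha\NN .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: the function $D$.} In \eqref{D} take $\psi=e^s$ on $J_-$ and $\psi=1-\eta$ on $J_+$. The principal value term is $\pv\int f\,ds/s$, where $f:=\gamma\widehat wh\psi$ equals $\gamma(c)$ at $s=0$. We write it as
\[
\int_{-\infty}^{-1}\frac fs\,ds+\int_{-1}^0\frac{f-\gamma(c)}s\,ds+\int_0^1\frac{f-\gamma(c)}\eta\,d\eta+\gamma(c)\log L .
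\]
The three integrals are bounded linear functionals of $f$ in $H^1(J_-)$ or in $H^1(0,1)$. The remaining terms of $\mathfrak p_c(h,\psi)$ are
\[
\int_{J_-}(\beta\partial_sh_-+qh_-)e^s\,ds-\frac1L\int_0^1\beta\,\partial_\eta h_+\,d\eta+L\int_0^1qh_+(1-\eta)\,d\eta .
\]
By Lemma \ref{lem:h} we conclude that
\begin{equation}\label{LD}
LD=d(L)+\gamma(c)L\log L,\qquad d(0)=\beta(1),\qquad|\partial_L^jd|\lp\LL\quad(L\ge0,\ j\le4).
\end{equation}

\textbf{Step 2: the function $I$.} By definition,
\[
LI=L\int_{J_-}h_-\,G(ce^s)\,ds+L^2\int_0^1h_+\,G(e^{-L(1-\eta)})\,d\eta-\beta(1)g_0(1)\,\partial_\eta h_+(1,L).
\]
By \eqref{data} and the remark after it, $|(y\partial_y)^jG|\lp\NN y^\alpha$ for both choices of $\alpha$. With Lemma \ref{lem:h} this gives
\begin{equation}\label{LI}
|\partial_L^j(LI)|\lp\LL c^\alpha\NN\qquad(L\ge0,\ j\le4).
\end{equation}
The bounds \eqref{DI} follow from \eqref{LD} and \eqref{LI}.

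\textbf{Step 3: the function $F$.} We write $F=L\widetilde F$, where
\[
\widetilde F:=\frac{\gamma(c)\,LI}{(LD)^2+\pi^2\gamma(c)^2L^2}.
\]
By \eqref{LD} there is $L_0$ with $1/L_0\lp1$ such that $LD\ge\beta(1)/2$ for $L\le L_0$. For $L\ge L_0$ we use the second term of the denominator. In both cases the reciprocal of the denominator is $\lp1$. This proves \eqref{Fb} for $L\ge1$. For $L\le1$ it gives
\[
|\widetilde F|\lp\NN,\qquad|\partial_L\widetilde F|\lp(1+|\log L|)\NN,\qquad|\partial_L^2\widetilde F|\lp L^{-1}\NN,
\]
and \eqref{Fb} follows again.
\end{proof}

We next differentiate $h$ in the spectral parameter with $y$ held fixed. The second derivative is singular at the critical layer, so we state the bounds in weak form. Let
\[
\mathcal Tf(L):=\pv\int_{-1}^1f(s-L)\,\frac{ds}s .
\]
Up to a reflection this is a truncated Hilbert transform, and it is bounded on $L^2(\R)$.

\begin{lemma}\label{lem:Theta}
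Let $f\in C_c^\infty(-\infty,0)$ with $\|f\|_{L^2}=1$. The function
\[
\Theta(L):=\int_{-\infty}^0h(e^\xi,e^{-L})f(\xi)\,d\xi
\]
is smooth on $(0,\infty)$, and
\begin{align*}
|\Theta|+L^{1/2}|\partial_L\Theta|&\lp\LL,\\
|\partial_L^2\Theta|&\lp L^{-3/2}\LL+|\mathcal Tf(L)|+|D|\,|f(-L)| .
\end{align*}
\end{lemma}

\begin{proof}
Smoothness follows from Lemma \ref{lem:h}, after writing the integral in the variables $s$ and $\eta$. Let $\widetilde h(s,L)$ denote $h$ in the coordinates $(s,L)$, on the region $s<L$. The derivative in $L$ at fixed $\xi$ is $\partial_s+\partial_L$. So we have to estimate $\widetilde h$, $(\partial_s+\partial_L)\widetilde h$ and $(\partial_s^2+2\partial_s\partial_L+\partial_L^2)\widetilde h$.

On $J_+$ we have $\widetilde h=h_+(s/L,L)$, and therefore
\begin{align*}
\partial_s\widetilde h&=L^{-1}\partial_\eta h_+,\qquad\qquad\partial_L\widetilde h=\partial_Lh_+-L^{-1}\eta\partial_\eta h_+,\\
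\partial_s\partial_L\widetilde h&=L^{-1}\partial_\eta\partial_Lh_+-L^{-2}(\partial_\eta+\eta\partial_\eta^2)h_+,\\
\partial_L^2\widetilde h&=\partial_L^2h_+-2L^{-1}\eta\partial_\eta\partial_Lh_++L^{-2}(2\eta\partial_\eta+\eta^2\partial_\eta^2)h_+ .
\end{align*}
Since $ds=L\,d\eta$, the bound \eqref{hplus} shows that the two first order derivatives are $\lp L^{-1/2}\LL$ in $L^2(ds)$, and that the two second order derivatives are $\lp L^{-3/2}\LL$. On $J_-$ all four are $\lp1$ by Lemma \ref{lem:h}(i).

The function $\widetilde h$ is continuous across $s=0$. The function $\partial_L\widetilde h$ has zero trace there from both sides, because $\eta\partial_\eta h_+\in H^1$ and $\partial_\eta h_+\in L^2$. Hence these piecewise derivatives are the distributional ones.

It remains to consider $\partial_s^2\widetilde h$. By \eqref{D}, in the sense of distributions,
\[
\partial_s^2\widetilde h=\frac{q\widetilde h-\partial_s\beta\,\partial_s\widetilde h}{\beta}+\pv\frac{\Xi(s)}s-\frac D{\beta(c)}\delta(s),\qquad\Xi:=\frac{\gamma\widehat w\widetilde h}\beta .
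\]
We have $\Xi(0)=\gamma(c)/\beta(c)$. By Hardy's inequality the function $(\Xi(s)-\Xi(0)\mathbf 1_{|s|<1})/s$ is $\lp L^{-1/2}\LL$ in $L^2(-\infty,L)$, and so is the first term on the right. Pairing with $f(s-L)$, we obtain the lemma.
\end{proof}

\section{Bounds on the spectral density function: asymptotics at the axis}\label{sec:axis}

In this section $n\neq0$ is fixed and $\alpha=\mu-1/10$. The dependence of the constants on $k$ is still polynomial. Primes denote $\partial_s=\partial_\xi$.

We first introduce an outer and an inner solution. By \eqref{coef}, $|\PP_0(y^{-\mu}(1-y))|\lp y^{1-\mu}$. We remove this error using Lemma \ref{lem:right} with $c=0$ and weight $y^{\mu-1/2}$, and then use the equation to control two derivatives. This produces a function $Z(y)$ such that
\begin{equation}\label{Z}
\PP_0Z=0,\qquad Z(1)=0,\qquad|Z-y^{-\mu}|+|Z'+\mu Z|\lp y^{1/2-\mu}.
\end{equation}

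Next, let $\mathsf f(\lambda):={}_2F_1(\mu+\nu,\mu-\nu;1+2\mu;\lambda)$. Its Taylor coefficients are positive and $O(j^{-2})$. Hence $1\le\mathsf f(1)<\infty$, and the derivative of $\mathsf f$ grows at most logarithmically as $\lambda\to1$. Put $\vartheta(s):=\mathsf f(e^{-s})/\mathsf f(1)$ for $s\geq0$. Since $\mu^2-\nu^2=1$, the hypergeometric equation becomes
\begin{equation}\label{theta}
\vartheta''-2\mu\vartheta'=(w-1)\vartheta,\qquad\vartheta(0)=1,
\end{equation}
and we have $|\vartheta-1/\mathsf f(1)|\lesssim e^{-s}$ and $|\vartheta'|\lesssim e^{-s}(1+s^{-1/4})$. Finally, define
\begin{equation}\label{Lambda}
\Lambda:=\frac1{\mathsf f(1)}\Big[\int_0^1ZG\,\frac{dy}y-\beta(1)g_0(1)\,\partial_yZ(1)\Big].
\end{equation}
The integral converges because $1+\nu>\mu$, and $|\Lambda|\lp\NN$.

\begin{lemma}\label{lem:axis}
There is a real constant $D_*$, depending only on $n$, such that for $L\ge1$ and $j\le2$,
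\begin{equation}\label{asDI}
|\partial_L^j(D-D_*)|\lp c^{1/10},\qquad|\partial_L^j(I-\Lambda c^\mu)|\lp c^{\mu+1/10}\NN .
\end{equation}
Consequently,
\begin{equation}\label{asF}
\Big|\partial_L^j\Big(F-\frac{\Lambda c^\mu}{D_*^2+\pi^2}\Big)\Big|\lp c^{\mu+1/10}\NN .
\end{equation}
For every $k>0$ there are smooth data for which $\Lambda\ne0$.
\end{lemma}

\begin{proof}
\textbf{Step 1: approximation of $h$.} On $J_+$ let $R:=h-c^\mu\vartheta Z$. Using $\PP=\PP_0+\gamma(w-1)$, $\gamma=\beta+\beta'$, \eqref{Z} and \eqref{theta}, we compute
\[
\PP(\vartheta Z)=\beta'Z\big[(w-1)\vartheta-\vartheta'\big]-2\beta\vartheta'(Z'+\mu Z).
\]
Since $|\beta'|\lp y$ and $w-1=(e^s-1)^{-1}$, it follows that
\[
|\PP R|\lp c^{1/2}e^{-(\mu+1/2)s}(1+1/s).
\]
By Hardy's inequality, $\|e^{\alpha s}\PP R\|_{H^{-1}}\lp c^{1/2}$. Moreover $R$ vanishes at $s=L$, and at $s=0$ we have $|R|=|1-c^\mu Z(c)|\lp c^{1/2}$. We remove this boundary value with a fixed cutoff supported in $[0,1)$ and apply Lemma \ref{lem:right}. Using also the equation near $s=L$, we obtain
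\begin{equation}\label{R}
\|e^{\alpha s}R\|_{H^1(J_+)}\lp c^{1/2},\qquad\big|R'|_{s=L}\big|\lp c^{\alpha+1/2}.
\end{equation}

\textbf{Step 2: the bounds \eqref{asDI} without derivatives.} Recall that $|G|\lp\NN y^{1+\nu}$. In \eqref{IF}, the region $y<c$ contributes $O(c^{1+\nu}\NN)$. By \eqref{R}, the remainder $R$ contributes $O(c^{\alpha+1/2}\NN)$. In the contribution of $c^\mu\vartheta Z$ we replace $\vartheta$ by $1/\mathsf f(1)$ and extend the integral to $(0,1)$. The resulting error is
\[
\lp c^\mu\NN\Big[c+\int_c^1\frac cy\,y^{\nu-\mu}\,dy+\int_0^cy^{\nu-\mu}\,dy\Big]\lp c^{1+\nu}\NN .
\]
Now $1+\nu-\mu\ge(3-\sqrt5)/2>1/3$ and $\alpha+1/2=\mu+2/5$. Therefore
\begin{equation}\label{I0}
|I-\Lambda c^\mu|\lp c^{\mu+1/3}\NN .
\end{equation}

Let $h_*$ equal $h_-(s,0)$ for $s<0$ and $e^{-\mu s}\vartheta(s)$ for $s>0$. This real function depends only on $n$. By Lemma \ref{lem:h}(i), \eqref{Z} and \eqref{R}, we have $\|h-h_*\|_{H^1(-1,1)}\lp c^{1/2}$. On $(-1,1)$ the coefficients $\beta,\gamma,q$ differ from $1,1,\nu^2$ by $O(c)$ in $C^1$. Take in \eqref{D} a fixed real function $\psi(s)\in C_c^\infty(-1,1)$ with $\psi(0)=1$. We find that $|D-D_*|\lp c^{1/2}$, where
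\[
D_*:=\int h_*'\psi'+\nu^2h_*\psi\,ds+\pv\int wh_*\psi\,ds .
\]

\textbf{Step 3: derivatives.} On an interval of length one we have, for $j\le2$,
\[
\|\partial^jf\|_{L^\infty}\lesssim\|f\|_{L^\infty}+\|f\|_{L^\infty}^{1-j/4}\|\partial^4f\|_{L^\infty}^{j/4}.
\]
We apply this to $D-D_*$ and to $I-\Lambda c^\mu$, using Step 2 and \eqref{DI}. The worst case is $j=2$, which gives the bounds $\LL c^{1/4}$ and $\LL c^{\mu+7/60}\NN$. This proves \eqref{asDI}. The bound \eqref{asF} follows from \eqref{IF} and \eqref{coef}.

\textbf{Step 4: nontriviality.} Any $\phi_0\in C_c^\infty(0,1)$ is realized by the smooth data $v_0=(\phi_0/r,\,i\partial_r\phi_0/n,\,0)$. Put $T:=Z/y$. The equation $HZ=-\gamma T$ and the identity $H(yT)=yHT-2B\partial_yT-\gamma T$ show that $HT=2\beta\partial_yT$. Hence
\[
\mathsf f(1)\Lambda=\int_0^1g_0\,HZ\,dy=-\int_0^1T\,H\phi_0\,dy=-2\int_0^1\beta\,\phi_0\,\partial_yT\,dy .
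\]
By \eqref{Z}, $T$ is not constant. So $\Lambda\neq0$ for a suitable $\phi_0$.
\end{proof}

For the centerline asymptotics we also need the behavior of $h$ as $y\to0$.

\begin{lemma}\label{lem:ell}
Let $|n|=1$. There is a function $\ell\in C^2([0,1])$, with $\|\ell\|_{C^2}\lp1$ and $\ell(0)\ne0$, such that
\[
|h_-(s,c)-\ell(c)e^{s/2}|\lp e^s\qquad\text{for }s\le0 .
\]
\end{lemma}

\begin{proof}
It suffices to consider $s\le-1$. The functions $X_\pm:=h_-/2\pm\beta h_-'$ satisfy
\[
X_\pm'\mp\tfrac12X_\pm=\mathcal E_\pm:=\tfrac12(1-\beta)h_-'\pm\big(q-\tfrac14+\gamma w\big)h_- .
\]
By \eqref{coef} and Lemma \ref{lem:h}(i), $\|e^{-s}\partial_c^j\mathcal E_\pm\|_{L^2(-\infty,-1)}\lp1$ for $j\le2$. Since $X_-\in L^2$, we have
\[
X_+=e^{s/2}\Big(\ell+\int_{-\infty}^se^{-s_1/2}\mathcal E_+\,ds_1\Big),\qquad X_-=e^{-s/2}\int_{-\infty}^se^{s_1/2}\mathcal E_-\,ds_1 ,
\]
for some constant $\ell=\ell(c)$. The expansion follows from $h_-=X_++X_-$. The bounds on $\ell$ follow by solving the first formula for $\ell$ and averaging over $s\in(-2,-1)$.

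When $c=0$ the equation has a regular singular point at $e^s=0$, with exponents $\pm1/2$. The function $h_-(\cdot,0)\in H^1(J_-)$ is then a nonzero multiple of the Frobenius solution with exponent $1/2$. Hence $\ell(0)\neq0$.
\end{proof}

\section{Proof of the main theorems}

\subsection{Non-axisymmetric modes}

\begin{proposition}\label{prop:na}
For $k>0$, $n\ne0$ and $\tau\ge0$,
\begin{equation}\label{modena}
\|\phi(\tau)\|_{L^2(dy/y)}\lp\langle\tau\rangle^{-2}\NN .
\end{equation}
If $|n|=1$ and $\tau\ge1$, then
\begin{equation}\label{modec}
\Big|\lim_{y\to0}\frac{\phi(\tau,y)}{\sqrt y}-\frac{\Gamma(\sigma)e^{-i\pi\sigma/2}\,\ell(0)\Lambda}{D_*^2+\pi^2}\,\tau^{-\sigma}\Big|\lp\tau^{-\sigma-1/10}\NN .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: the proof of \eqref{modena}.} Take $\alpha=\alpha_1$, and let $f$ and $\Theta$ be as in Lemma \ref{lem:Theta}. By \eqref{rep},
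\[
\int\phi(\tau)f\,d\xi=\int_0^1e^{-i\tau c}F\Theta\,dc .
\]
This is $\lp\NN$ by Lemmas \ref{lem:F} and \ref{lem:Theta}, which is enough for $\tau\le1$.

For $\tau\ge1$ we integrate by parts twice. Note that $\partial_c=-c^{-1}\partial_L$ and $\partial_c^2=c^{-2}(\partial_L^2+\partial_L)$. As $c\to0$, both $F\Theta$ and $\partial_c(F\Theta)$ tend to zero, because $\alpha_1>1$. As $c\to1$, we have $F\Theta\to0$ and $|\partial_c(F\Theta)|\lp\NN$. The same two lemmas then give
\begin{align*}
\tau^2\Big|\int\phi(\tau)f\,d\xi\Big|&\lp\NN+\int_0^\infty e^L\big|(\partial_L^2+\partial_L)(F\Theta)\big|\,dL\\
&\lp\NN+\NN\int_0^\infty e^{-(\alpha_1-1)L}\LL\big(L^{-1/2}+|\mathcal Tf(L)|+|f(-L)|\big)\,dL .
\end{align*}
The last integral is bounded, by the Cauchy--Schwarz inequality and the $L^2$ bound for $\mathcal T$. We obtain \eqref{modena} by duality.

\textbf{Step 2: the proof of \eqref{modec}.} Now $\mu=\sqrt5/2$ and $\sigma=\mu+1/2$. By \eqref{hpoint} and Lemma \ref{lem:ell}, $|h(y,c)|\lp\LL(y/c)^{1/2}$ for all $y$ and $c$. Dominated convergence in \eqref{rep} gives
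\[
\lim_{y\to0}\frac{\phi(\tau,y)}{\sqrt y}=\int_0^1e^{-i\tau c}S(c)\,dc,\qquad S:=c^{-1/2}\ell F .
\]
Fix a smooth cutoff $\chi$ that equals $1$ near $0$ and vanishes for $c\ge1/e$. By \eqref{Fb}, the function $(1-\chi)S$ vanishes at $c=1$ and has an integrable second derivative. Its contribution is $\lp\tau^{-2}\NN$. By \eqref{asF},
\[
\chi S=\frac{\ell(0)\Lambda}{D_*^2+\pi^2}\,\chi c^{\sigma-1}+S_1,\qquad|\partial_c^jS_1|\lp c^{\sigma-9/10-j}\NN\quad(j\le2).
\]
For the first term we use the standard formula
\[
\int_0^\infty e^{-i\tau c}\chi c^{\sigma-1}dc=\Gamma(\sigma)e^{-i\pi\sigma/2}\tau^{-\sigma}+O(\tau^{-2}).
\]
For $S_1$ we integrate by parts once on $(0,1)$, and once more on $(1/\tau,1)$. Since $0<\sigma-9/10<1$, the result is $\lp\tau^{-\sigma-1/10}\NN$.
\end{proof}

\subsection{Axisymmetric modes}\label{sec:ax}
Let $U=r^2$ and $n=0$. Then $y=r^2$, $Q$ is constant, and \eqref{ray} gives
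\[
H_0\phi(\tau)=e^{-i\tau y}\Omega_0,\qquad H_0:=-\partial_y^2+\frac{k^2}{4y},\qquad\Omega_0:=H_0\phi_0 .
\]
Here $\phi$ is a smooth function of $y\in[0,1]$ that vanishes at both ends. With $\NN$ as in \eqref{data} we have $\|\Omega_0\|_{C^2}\lp\NN$. The azimuthal vorticity of the data is $(4ir/k)\,\Omega_0\,e^{ikz}$.

\begin{proposition}\label{prop:ax}
For $k>0$ and $\tau\geq0$,
\[
\|\phi(\tau)\|_{L^2(dy/y)}\lp\langle\tau\rangle^{-2}\sqrt{\log(2+\tau)}\,\NN .
\]
If $\Omega_0(0)\ne0$, then $\liminf_{\tau\to\infty}\tau^2(\log\tau)^{-1/2}\|\phi(\tau)\|_{L^2(dy/y)}>0$.
\end{proposition}

\begin{proof}
If $\psi\in H^1_0(0,1)$ and $f:=yH_0\psi\in L^2(dy/y)$, then
\begin{equation}\label{dual}
\int_0^1\phi(\tau)f\,\frac{dy}y=\int_0^1e^{-i\tau y}\Omega_0\psi\,dy .
\end{equation}

For the upper bound, we take any $f$ with $\|f\|_{L^2(dy/y)}=1$ and solve for $\psi$. Since $\|\psi\|_{L^2(dy/y)}\le\|\partial_y\psi\|_{L^2}$, the energy estimate gives $\|\partial_y\psi\|_{L^2}\le1$. The equation then gives $\|\sqrt y\,\partial_y^2\psi\|_{L^2}\lp1$. By the Cauchy--Schwarz inequality,
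\[
\frac{|\psi(y)|}{y}+|\partial_y\psi(y)|+\int_y^1|\partial_y^2\psi|\lp\sqrt{\log(2/y)} .
\]
This suffices for $\tau\le2$. For $\tau\ge2$ we integrate by parts in \eqref{dual} once on $(0,1)$, with no boundary terms, and once more on $(1/\tau,1)$. Each resulting term is $\lp\tau^{-2}\sqrt{\log\tau}\,\NN$.

For the lower bound we choose $\psi:=\tau^{-2}e^{i\tau y}y^{-1}\chi_\tau(y)$. Here $\chi_\tau\in C_c^\infty(1/\tau,1)$ equals $1$ on $[2/\tau,1/2]$ and satisfies $|\partial_y^j\chi_\tau|\lesssim y^{-j}$ for $j\le2$. Then $|f|\lp1$ and $f$ is supported in $(1/\tau,1)$, so $\|f\|_{L^2(dy/y)}\lp\sqrt{\log\tau}$. The right side of \eqref{dual} equals $\tau^{-2}(\Omega_0(0)\log\tau+O(1))$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Let $\widehat u(t,k)$ be the Fourier transform of $u$ in $z$. Integrating by parts in $\theta$, we see that the norms $\NN$ of the modes $(k,n)$ satisfy $|n|^j\NN\lesssim_j\|\widehat u_0(k)\|_{C^{9+j}(\overline\D)}$. We can therefore sum \eqref{modena} in $n$. For some absolute constant $m_1$ and all real $k\ne0$,
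\begin{equation}\label{sumn}
\|\widehat u^{\,r}_{\rm na}(t,k)\|_{L^2(\D)}\lesssim\langle kt\rangle^{-2}\langle k\rangle^{m_1}\|\widehat u_0(k)\|_{H^{m_1}(\D)} .
\end{equation}
For $U=r^2$, Proposition \ref{prop:ax} gives the same bound for $\widehat u^{\,r}_{\rm ax}$, with the extra factor $\sqrt{\log(2+|k|t)}$.

The pressure solves
\begin{equation}\label{press}
\Delta p=-2\partial_z(U'u^r),\qquad\partial_rp|_{r=1}=0 .
\end{equation}
Hence $\|\nabla p\|_{L^2}\le2\|U'u^r\|_{L^2}$, and this holds for each mode separately. Summing over the integers $k\ne0$, we obtain \eqref{damp} and \eqref{dampax}.

By \eqref{euler},
\begin{equation}\label{profile}
\partial_t\big[u(t,x,z+tU)\big]=-\big(U'u^re_z+\nabla p\big)(t,x,z+tU).
\end{equation}
The shift in $z$ preserves $L^2$ norms, so by (i) the right side is integrable in time. This proves (ii). The limit satisfies $u_\infty^r=0$ because $u^r(t)\to0$ in $L^2$.

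Only the modes $n=\pm1$ contribute to $u_\perp$ on the axis. Since $re^{in\theta}=x\cdot(1,in)$ for these $n$, the mode $(k,n)$ contributes
\[
e^{ikz}\,(1,in)\lim_{r\to0}\frac{\phi}{r}=e^{ikz}\,(1,in)\sqrt{b'(0)}\,\lim_{y\to0}\frac{\phi}{\sqrt y}.
\]
We insert \eqref{modec} with $\tau=kt$ and sum over $k$. This gives \eqref{center}. \qed

\subsection{Proof of Theorem \ref{thm2}}
Let $n\neq0$. By \eqref{main} we have $\partial_\tau(e^{i\tau y}\omega)=-i\gamma e^{i\tau y}\phi$. So \eqref{modena} implies that $e^{i\tau y}\omega(\tau)$ has a limit $\omega_\infty$ in $L^2(dy)$. Its Abel means have the same limit. Since $\int_0^\infty e^{i\tau\zeta}\phi(\tau)\,d\tau=-i\phi_\zeta$ for $\operatorname{Im}\zeta>0$, these means are
\[
\epsilon\int_0^\infty e^{-\epsilon\tau}e^{i\tau y}\omega(\tau,y)\,d\tau=\gamma(y)\big(g_0(y)-\phi_{y+i\epsilon}(y)\big).
\]
Letting $\epsilon\to0$ and using \eqref{trace} and \eqref{asDI}, we obtain
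\[
\omega_\infty(y)=\frac{\gamma(y)I(y)}{D(y)+i\pi\gamma(y)}=\frac{\Lambda}{D_*+i\pi}\,y^\mu+O(y^{\mu+1/10})\qquad\text{as }y\to0 .
\]
As $y=b'(0)r^2+O(r^4)$ and $2\mu=\sqrt{n^2+4}$, this is \eqref{depl}. The coefficient $A_{k,n}$ is a nonzero multiple of $\Lambda$. For $|n|=1$ the same is true of the leading coefficient in \eqref{modec}. The last statement of Lemma \ref{lem:axis} completes the proof of (i).

If $v_0^r\not\equiv0$, then $g_0\neq0$. Conservation of $\|g\|_{\mathcal H}$ shows that $\omega_\infty\ne0$. Choose $\chi\in C_c^\infty(0,1)$ with $\int\omega_\infty\chi\,dy\neq0$. For $\tau\ge1$,
\[
\Big|\int_0^1e^{i\tau y}\omega(\tau)\chi\,dy\Big|=\Big|\int_0^1\phi(\tau)H(e^{i\tau y}\chi)\,dy\Big|\le C_{\chi,k,n}\,\tau^2\|\phi(\tau)\|_{L^2(dy/y)} .
\]
The left side has a positive limit, which proves the first lower bound in (ii). The second is contained in Proposition \ref{prop:ax}. \qed

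\subsection{Proof of Theorem \ref{thm3}}
Normalize $\|\langle z\rangle u_0\|_{H^m}=1$. If $m$ is large enough, then $\|\widehat u_0(k)\|_{H^{m_1}(\D)}\lesssim\langle k\rangle^{-m_1-1}$. By \eqref{sumn} and its axisymmetric version,
\[
\|\widehat u^{\,r}(t,k)\|_{L^2(\D)}\lesssim\langle kt\rangle^{-3/2}\langle k\rangle^{-1}.
\]
Then \eqref{press} and \eqref{profile} give
\[
\|\widehat u(t,k)\|_{L^2(\D)}\lesssim\langle k\rangle^{-1}\big(1+\min\{t,1/|k|\}\big).
\]
Both upper bounds follow by squaring and integrating in $k$.

For the lower bound we follow Landahl \cite{Lan}. The axisymmetric part of $\int u_0^r\,dz$ vanishes by the divergence condition, so this function contains a mode $n\ne0$. Let $v(t,k)$ and $p(t,k)$ be the corresponding modes of $\widehat u$ and $\widehat p$. Since $p(t,k)$ has mean zero on $\D$, equation \eqref{press} and Poincar\'e's inequality give $\|p(t,k)\|_{H^1(\D)}\lesssim|k|$. Hence, for $t\geq1$ and $|k|t\le\epsilon\leq1$, we have in $L^2(\D)$
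\[
e^{ikUt}v^r(t,k)=v_0^r(k)+O(\epsilon),\qquad e^{ikUt}v^z(t,k)=v_0^z(k)-tU'v_0^r(k)+O(\epsilon t).
\]
The function $k\mapsto v_0^r(k)$ is continuous and does not vanish at $k=0$. We fix $\epsilon$ small. Then $\|v^z(t,k)\|_{L^2(\D)}\ge c_0t$ for all large $t$ and all $|k|\le\epsilon/t$, with some $c_0>0$. Integration in $k$ completes the proof. \qed

\end{document}
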